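# Strongly exponential lower bounds for monotone circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit monotone function of $N$ bits that requires monotone circuits of size $2^{\Omega(N)}$. The best previous bound for an explicit function was $2^{N^{1/2-o(1)}}$. Our function lies in $\mathsf{NC}^2$, and the bound also holds for monotone real circuits. We further show that $k$-clique on $V$ vertices has monotone complexity $\binom Vk^{\Theta(1)}$ for all $2\le k\le V/2$, and we obtain strongly exponential lower bounds for cutting planes and for extension complexity. One step of the proof resembles an inclusion–exclusion argument about connectors and separators from the study of multi-separator polytopes.

## 1. Introduction

A *monotone circuit* consists of binary $\wedge$ and $\vee$ gates. A *monotone real circuit* [Pud97] may use any nondecreasing function $\mathbb R^2\to\mathbb R$ as a gate. Size is the number of gates. By counting, most monotone functions of $N$ bits need monotone circuits of size $2^{\Omega(N)}$. We solve the long-standing problem of exhibiting such a function.

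### Previous results

Razborov [Raz85] proved the first superpolynomial lower bound. After work of Alon and Boppana [AB87], Andreev [And87], and Harnik and Raz [HR00], the record for an explicit function became $2^{N^{1/2-o(1)}}$, due to Cavalar, Kumar and Rossman [CKR22]. Even $2^{\omega(\sqrt N)}$ is listed as open in [CKMS24]. Pitassi and Robere [PR17] proved a $2^{\Omega(N)}$ bound for monotone *formulas*.

For $k$-clique on $V$ vertices, the bound $V^{\Omega(k)}$ was known for $k\le V^{1/2-\epsilon}$, and the largest bound over all $k$ was $2^{\widetilde\Omega(\sqrt V)}$ [BM25, dRV25]. Weakly exponential bounds for functions in $\mathsf P$ appear in [Tar88, GKRS19, dRV25, CGRSS25]. Recently, Rao [Rao26] proved $2^{\Omega(\sqrt V)}$ for perfect matching. See [CFMSY26] for further recent work based on sunflowers.

### New results

"Explicit" means constructible in polynomial time.

**Theorem 1.** There are explicit monotone functions $f_N:\{0,1\}^N\to\{0,1\}$ that require monotone circuits, and even monotone real circuits, of size $2^{\Omega(N)}$. They lie in $\mathsf{NC}^2$ and have monotone span programs of size at most $N$ over $\mathbb F_2$.

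**Theorem 2.** There is $c>0$ such that, for all $2\le k\le V/2$, every monotone real circuit for $k$-clique on $V$ vertices has size at least $\binom Vk^{c}$.

**Theorem 3.** There are explicit unsatisfiable 3-CNFs with $O(N)$ variables and clauses whose cutting planes refutations require $2^{\Omega(N)}$ lines.

**Theorem 4.** There are explicit bounded-degree graphs on $N$ vertices whose stable set polytopes have extension complexity $2^{\Omega(N)}$.

All four bounds are optimal up to the constant in the exponent. For comparison with Theorem 3, bounds $2^{\widetilde\Omega(N)}$ were known for CNFs with $N$ variables, logarithmic width and polynomially many clauses [FPPR17, HP17].

For Theorem 4, the previous record for explicit $0/1$-polytopes in dimension $N$ was $2^{\Omega(N/\log N)}$. It is due to Göös, Jain and Watson [GJW18], who conjectured that the logarithm can be removed. We use their construction with a different gadget. For semidefinite relaxations of $N$-variable constraint satisfaction problems, Kothari and Lin [KL26] recently proved $2^{\Omega(N/\log^2N)}$.

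### The idea and related work

Andres, Di Gregorio, Irmai, Naumann and Zhao [ADINZ26] encode the monotone properties "$U$ is an $f$-connector" in a vector $x^U$. Their main tool (Appendix B) is the inclusion–exclusion sum $x^A+x^B-x^{A\cap B}-x^{A\cup B}$. It cancels every coordinate that is additive in $U$. Its positive part is the indicator of
$$F_{AB}=\{f: A\cup B\text{ is an }f\text{-connector, but }A\text{ and }B\text{ are not}\}.$$
They also use the duality between packing connectors and finding small separators (Appendix D.4).

One step of our proof resembles these arguments: we show that an analogue of $F_{AB}$ is almost empty. For each positive test input $x$, we define when a set of negative test inputs is an *$x$-connector*. We then show that an additive functional $M_x$ nearly detects this property: it is tiny on non-connectors, and much larger on sets that carry a large flow. By inclusion–exclusion, a union of two non-connectors carries no large flow. Deleting a small separator therefore makes it a non-connector again.

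The separator must work for almost all $x$ at once. This is possible because the number of *types* of flows is much smaller than the inverse of the error in $M_x$. Our definition of connectors and the estimates for $M_x$ are new, and the circuit bounds use no theorem of [ADINZ26] as a black box.

The other ingredients have the following sources.

- Charging a small error to each gate is Razborov's method [Raz85].
- The test inputs come from lifting [RM99, GP18, GGKS20, GKRS19].
- The functional $M_x$ follows [CLRS16, LRS15].
- Decompositions into subcubes appear, for gadgets of growing size, in [GLMWZ16, KMR17]. Part [Par26] uses a constant-size index gadget to bound nonnegative tensor rank.

## 2. The general lower bound

Unless stated otherwise, expectations are uniform, and $\mu$ denotes the uniform probability measure.

Let $\Phi$ be a set of constraints on $z\in\{0,1\}^n$, where constraint $c$ depends on the coordinates in $I_c\subseteq[n]$. We identify $\rho\in\{0,1,*\}^n$ with a subcube, and write $|\rho|$ for its number of fixed coordinates. For $D:\{0,1\}^n\to\mathbb R$, let $D(\rho)$ be the average of $D$ on $\rho$.

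We call $D$ a *pseudo-density of degree $2d$ for $\Phi$* if:

- **(D1)** $\mathbb E D=1$, and $|D(z)|\le 2^n$ for all $z$.
- **(D2)** If $|\rho|\le 2d$, then $D(\rho)=0$ or $D(\rho)\ge1$.
- **(D3)** If $|\rho|\le 2d$ and a single constraint is violated at every point of $\rho$, then $D(\rho)=0$.

Put $X=[q]^n$, $\Sigma=\{0,1\}^q$ and $Y=\Sigma^n$. For $x\in X$ and $y\in Y$, let
$$y[x]=(y_{1,x_1},\dots,y_{n,x_n}).$$
Our circuits have one input for each pair $(c,a)$ with $c\in\Phi$ and $a\in[q]^{I_c}$. Define Boolean test inputs $u^x$ and $v^y$ by
$$u^x_{c,a}=1\iff a=x|_{I_c},\qquad\quad v^y_{c,a}=1\iff (y_{i,a_i})_{i\in I_c}\text{ satisfies }c.$$

**Theorem 5.** For every $\delta>0$ there is $q_0$ with the following property. Let $q\ge q_0$, let $d\ge\delta n$ be an integer, and suppose $\Phi$ has a pseudo-density of degree $2d$. Then every monotone real circuit that outputs $1$ on all $u^x$ and $0$ on all $v^y$ has more than $q^{d/30}$ gates.

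The point is that $q_0$ does not depend on $n$. Sections 3–6 prove Theorem 5, and Section 7 derives Theorems 1–4.

### Parameters

Set
$$t=\lceil 42\log_2q\rceil,\qquad \Lambda=\lceil3(t+1)^2\ln q\rceil,\qquad h=\lfloor d/30\rfloor,$$
$$\Delta=q^{d/30},\qquad\theta=\Delta^{-4},\qquad\varepsilon=\Delta^{-5},\qquad\kappa=\Delta^{-6}.$$
Since $\Lambda=O(\log^3q)$, we can choose an integer $q_0\ge3$ such that $4\Lambda+4\le q^{\delta/30}$ for all $q\ge q_0$. Then
$$64^n\le(4\Lambda+4)^n\le\Delta,\qquad 2^{n+1}\kappa\le\varepsilon.\tag{1}$$

For $\beta:Y\to\mathbb R$, define
$$M_x(\beta)=\mathbb E_y\big[\beta(y)\,D(y[x])\big].$$
This is linear in $\beta$. By (D1),
$$M_x(1)=1,\qquad |M_x(\beta)|\le2^n\,\mathbb E|\beta|.\tag{2}$$
The *mass* of a nonnegative function is its expectation. From now on, "almost all $x$" means all but a $\Delta^{-17}$ fraction of $X$.

## 3. Connectors and separators

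We need a cover-free family, a notion going back to [KS64].

**Lemma 1.** There is a family $\mathcal S$ of at most $\Lambda$ subsets of $[q]$ such that, for every $j\in[q]$ and every $K\subseteq[q]\setminus\{j\}$ with $|K|\le t$, some $S\in\mathcal S$ contains $j$ and is disjoint from $K$.

*Proof.* Choose $\Lambda$ independent random sets, each containing each element independently with probability $1/(t+1)$. One such set works for a given $(j,K)$ with probability at least $1/(e(t+1))$. There are at most $q^{t+1}$ pairs $(j,K)$, and $q^{t+1}\exp(-\Lambda/(e(t+1)))<1$. ∎

Fix such a family $\mathcal S$.

**Fibres.** For $\gamma:Y\to\mathbb R_{\ge0}$ and $1\le i\le n+1$, let
$$\gamma^{(i)}(y_i,\dots,y_n)=\mathbb E_{y_1,\dots,y_{i-1}}\,\gamma(y).$$
Thus $\gamma^{(1)}=\gamma$ and $\gamma^{(n+1)}=\mathbb E\gamma$. For $i\le n$, the *level-$i$ fibre* of $\gamma$ at $y_{>i}$ is the function $b(w)=\gamma^{(i)}(w,y_{>i})$ on $\Sigma$. Its mean is $\gamma^{(i+1)}(y_{>i})$.

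For $b:\Sigma\to\mathbb R_{\ge0}$, $j\in[q]$ and $\sigma\in\{0,1\}$, write
$$\bar b=\mathbb E b,\qquad b[j,\sigma]=\mathbb E_w\big[b(w)\mathbf 1_{w_j=\sigma}\big],\qquad \hat b(j)=b[j,0]-b[j,1].$$

**Types.** A *type* is a tuple $L=(\rho;S_1,\dots,S_n)$ such that:

- $|\rho|\le d$ and $D(\rho)\ge1$;
- each $S_i\subseteq[q]$ is a member of $\mathcal S$ or a singleton;
- $S_i\notin\mathcal S$ for at most $h$ indices $i$.

The type *covers* $x$ if $x_i\in S_i$ for all $i$. By (1), the number of types is at most
$$(3\Lambda+3)^nq^h\le\Delta^2.\tag{3}$$

**Flows and connectors.** The symbol $*$ *allows* both bits, and each of the symbols $0,1$ allows only itself. A function $\gamma:Y\to\mathbb R_{\ge0}$ is an *$L$-flow* if, for every $i$, every level-$i$ fibre $b$ satisfies
$$b[j,\sigma]\ge\bar b/4\qquad\text{for all }j\in S_i\text{ and all }\sigma\text{ allowed by }\rho_i.\tag{4}$$
These are homogeneous linear inequalities in $\gamma$, so the $L$-flows form a closed convex cone.

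A set $U\subseteq Y$ is an *$x$-connector* if it contains the support of a nonzero $L$-flow for some type $L$ covering $x$. Supersets of $x$-connectors are $x$-connectors, and the empty set is not one.

**Lemma 2.** For all $x\in X$ and $c\in\Phi$, the set $\{y: y[x]\text{ violates }c\}$ is not an $x$-connector.

*Proof.* Let $\gamma$ be a nonzero $L$-flow, where $L=(\rho;S_1,\dots,S_n)$ covers $x$. Since $D(\rho)\ge1$, (D3) gives a point $z\in\rho$ that satisfies $c$.

Choose $y_n,y_{n-1},\dots,y_1$ in this order. If $\gamma^{(i+1)}(y_{>i})>0$, then (4) with $j=x_i$ gives $y_i$ such that $y_{i,x_i}=z_i$ and $\gamma^{(i)}(y_i,y_{>i})>0$. Starting from $\mathbb E\gamma>0$, we obtain $y$ with $\gamma(y)>0$ and $y[x]=z$. So the support of $\gamma$ is not contained in the given set. ∎

**Lemma 3 (large flow or small separator).** Let $U\subseteq Y$ and let $L$ be a type. Suppose no $L$-flow $\gamma\le\mathbf 1_U$ has mass at least $\theta$. Then there is $Z\subseteq Y$ with $\mu(Z)<\theta$ such that $U\setminus Z$ supports no nonzero $L$-flow.

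*Proof.* By compactness, there is an $L$-flow $\gamma\le\mathbf 1_U$ of maximum mass. Let $Z=\{y:\gamma(y)=1\}$. Then $\mu(Z)\le\mathbb E\gamma<\theta$. If $U\setminus Z$ supported a nonzero $L$-flow, we could add a small positive multiple of it to $\gamma$, contradicting maximality. ∎

## 4. Splitting a function into subcubes

Call $b:\Sigma\to\mathbb R_{\ge0}$ *$(j,*)$-exact* if $b[j,0]=b[j,1]$. For $\sigma\in\{0,1\}$, call it *$(j,\sigma)$-exact* if $b[j,1-\sigma]=0$.

Suppose that, for every $i$, all level-$i$ fibres of $\gamma$ are $(x_i,\rho_i)$-exact. Then
$$M_x(\gamma)=D(\rho)\,\mathbb E\gamma.\tag{5}$$
Indeed, for $\gamma\ne0$, sample $y$ with probability proportional to $\gamma$. Given $y_{>i}$, the law of $y_i$ is proportional to the fibre at $y_{>i}$. So $y_{i,x_i}$ is conditionally a uniform bit if $\rho_i=*$, and equals $\rho_i$ otherwise. Hence $y[x]$ is uniform on $\rho$.

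**The basic split.** Given $j$, every $b\ge0$ can be written as $b=b_*+b_0+b_1$, where each $b_r$ is nonnegative and $(j,r)$-exact, and
$$\bar b_0+\bar b_1=|\hat b(j)|.\tag{6}$$
To obtain $b_*$, scale $b$ down on the heavier of the halves $\{w_j=0\}$ and $\{w_j=1\}$ until they have equal mass. The remainder is supported on the heavier half.

**Splitting at level $i$.** Suppose every level-$i$ fibre $b$ of $\gamma$ is written as a sum $\sum_\ell b_\ell$ of nonnegative parts, indexed by a common set of labels. Define
$$\gamma_\ell(y)=\gamma(y)\,\frac{b_\ell(y_i)}{b(y_i)},$$
where $b$ is the fibre at $y_{>i}$. If $b(y_i)=0$, then $\gamma(y)=0$, and we put $\gamma_\ell(y)=0$.

We have $\sum_\ell\gamma_\ell=\gamma$, and the level-$i$ fibres of $\gamma_\ell$ are the parts $b_\ell$. The multiplier depends only on $y_i,\dots,y_n$. Hence each fibre of $\gamma_\ell$ at a level below $i$ is a nonnegative multiple of the corresponding fibre of $\gamma$. In particular, *splitting at level $i$ preserves exactness and condition (4) at all lower levels.*

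**Splitting processes.** Let $\beta:Y\to[0,1]$ be a function that does not depend on $x$. A *splitting process* for $\beta$ starts with the single piece $\beta$. In step $i=1,\dots,n$, it splits every current piece at level $i$, subject to these rules:

- At most $4\Lambda+4$ labels are used.
- Each label $\ell$ has a symbol $r(\ell)\in\{0,1,*\}$, and all parts with label $\ell$ are $(x_i,r(\ell))$-exact.
- Steps $1,\dots,i$ depend on $x$ only through $x_1,\dots,x_i$.

There are at most $\Delta$ final pieces, and they sum to $\beta$. The symbols received by a final piece form a subcube $\rho$, for which (5) holds.

Call step $i$ *tight* if, for every $x$, every fibre $b$ split in that step satisfies
$$\sum_{\ell:\,r(\ell)\ne*}\bar b_\ell\le|\hat b(x_i)|.$$

**Lemma 4.** Fix $I\subseteq[n]$, and suppose all steps outside $I$ are tight. Call a final piece *wide* if its subcube fixes more than $d$ coordinates outside $I$. For almost all $x$, the wide pieces have total mass at most $\kappa$.

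*Proof.* For a piece $\gamma$, let $k(\gamma)$ count the symbols other than $*$ that it has received in steps outside $I$. Define
$$P_i=\sum_{\gamma\text{ present after step }i}q^{k(\gamma)}\,\mathbb E\big[(\gamma^{(i+1)})^2\big].$$
Then $P_0=\mathbb E\beta^2\le1$. We claim that $\mathbb E_{x_i}P_i\le P_{i-1}$ for all $x_1,\dots,x_{i-1}$.

Consider a piece $\gamma$ present after step $i-1$, and its level-$i$ fibre $b$ at some $y_{>i}$. Neither depends on $x_i$. Up to the common factor $q^{k(\gamma)}$ and the averaging over $y_{>i}$, this fibre contributes $\mathbb E b^2$ to $P_{i-1}$.

If $i\in I$, its parts contribute $\sum_\ell\bar b_\ell^{\,2}\le\bar b^{\,2}\le\mathbb E b^2$ to $P_i$.

If $i\notin I$, then by tightness they contribute
$$\sum_{r(\ell)=*}\bar b_\ell^{\,2}+q\sum_{r(\ell)\ne*}\bar b_\ell^{\,2}\ \le\ \bar b^{\,2}+q\,\hat b(x_i)^2.$$
The average of the right side over $x_i\in[q]$ is $\bar b^{\,2}+\sum_{j}\hat b(j)^2$. This is at most $\mathbb E b^2$ by Bessel's inequality, since the functions $1,(-1)^{w_1},\dots,(-1)^{w_q}$ are orthonormal. The claim follows, and so $\mathbb E_xP_n\le1$.

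Let $T$ be the total mass of the wide pieces. By Cauchy–Schwarz,
$$T^2\le\Delta\sum_{\gamma\text{ wide}}(\mathbb E\gamma)^2\le\Delta\,q^{-d}P_n=\Delta^{-29}P_n.$$
Markov's inequality gives $\Pr_x[T>\kappa]\le\Delta^{-29}\kappa^{-2}=\Delta^{-17}$. ∎

## 5. The functional detects connectors

**Lemma 5.** Let $\beta:Y\to[0,1]$. For almost all $x$, both of the following hold:

1. $M_x(\beta)\ge-\varepsilon$.
2. If the support of $\beta$ is not an $x$-connector, then $M_x(\beta)\le\varepsilon$.

*Proof.* Call a position $j$ *biased* for a nonzero $b:\Sigma\to\mathbb R_{\ge0}$ if $\min_\sigma b[j,\sigma]<\bar b/4$. If $b$ has more than $t$ biased positions, then
$$\bar b\le2^{-t/6}\max b\le q^{-7}\max b.\tag{7}$$
To see this, consider the distribution on $\Sigma$ proportional to $b$. Its entropy is at least $q-\log_2(\max b/\bar b)$. Each biased bit has entropy at most $H_2(1/4)<5/6$, where $H_2$ is the binary entropy function. By subadditivity, the entropy is at most $q-t/6$. This proves (7).

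*The process.* In step $i$, apply the basic split at $j=x_i$ to every level-$i$ fibre of every piece. Label each nonzero part $b_r$ as follows.

- If $b_r$ has at most $t$ biased positions, let $S$ be the first member of $\mathcal S$ that contains $x_i$ and no biased position other than possibly $x_i$. It exists by Lemma 1. Use the label $(r,S)$.
- Otherwise, use the label $(r,\text{heavy})$ and put $S=\{x_i\}$.

Both kinds of label have symbol $r$. Labels not used for a fibre receive the zero part. There are at most $3\Lambda+3$ labels, and every step is tight by (6).

In both cases, $b_r[j,\sigma]\ge\bar b_r/4$ for all $j\in S$ and all $\sigma$ allowed by $r$. For $j=x_i$ this follows from exactness, and the other $j\in S$ are not biased. So each final piece satisfies (4) at every level, for the subcube $\rho$ and the sets $S_i\ni x_i$ given by its labels.

*Pieces with many heavy labels.* Let $\beta=\gamma_0,\gamma_1,\dots,\gamma_n$ be the successive pieces leading to a final piece, and put $m_i=\max\gamma_i^{(i+1)}$. Then $m_0\le1$ and $m_n=\mathbb E\gamma_n$.

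The level-$i$ fibres of $\gamma_i$ are bounded pointwise by $m_{i-1}$. Hence $m_i\le m_{i-1}$. If the $i$-th label is heavy, then (7) gives $m_i\le q^{-7}m_{i-1}$. A final piece with more than $h$ heavy labels therefore has mass at most $q^{-7(h+1)}\le\Delta^{-7}$. All such pieces together have mass at most $\Delta^{-6}=\kappa$.

*Conclusion.* Apply Lemma 4 with $I=\emptyset$. For almost all $x$, the pieces that are wide or have more than $h$ heavy labels have total mass at most $2\kappa$. By (1) and (2), they contribute at most $\varepsilon$ in absolute value to $M_x(\beta)$.

Every other piece $\gamma$ has $|\rho|\le d$, so it contributes $D(\rho)\,\mathbb E\gamma\ge0$. This proves part 1.

If one of these contributions is positive, then $\gamma\ne0$, and $D(\rho)\ge1$ by (D2). So $\gamma$ is a nonzero flow for a type covering $x$. Since $\gamma\le\beta$, the support of $\beta$ is an $x$-connector. This proves part 2. ∎

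**Lemma 6.** Let $\gamma:Y\to[0,1]$ be an $L$-flow. For almost all $x\in X$, if $L$ covers $x$, then
$$M_x(\gamma)\ge4^{-n}\,\mathbb E\gamma-\varepsilon.$$

*Proof.* Write $L=(\rho;S_1,\dots,S_n)$, and let $I$ be the set of coordinates fixed by $\rho$. We define a splitting process for $\gamma$ with at most one *marked* piece at any time. Initially $\gamma_0=\gamma$ is marked. If a marked piece $\gamma_i$ exists after step $i$, it will satisfy
$$\gamma_i^{(i+1)}=4^{-i}\gamma^{(i+1)}.\tag{8}$$

In step $i$, split each unmarked piece by the basic split at $x_i$, with labels $0,1,*$. If $x_i\notin S_i$, do the same to the marked piece and discard the mark.

Now suppose that a marked piece exists and $x_i\in S_i$. By (8) for step $i-1$, each of its level-$i$ fibres $b$ satisfies (4). So there is an $(x_i,\rho_i)$-exact function $b_\sharp$ with $0\le b_\sharp\le b$ and mean exactly $\bar b/4$. Explicitly, if $\rho_i=*$, scale $b$ down to mass $\bar b/8$ on each half $\{w_{x_i}=\sigma\}$. Otherwise, keep mass $\bar b/4$ on the half $\{w_{x_i}=\rho_i\}$ and none on the other half.

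Give $b_\sharp$ a fourth label $\sharp$, with symbol $\rho_i$, and apply the basic split to $b-b_\sharp$. The piece with label $\sharp$ becomes the marked piece. It satisfies (8).

For $i\notin I$ we have $\hat b_\sharp(x_i)=0$, so step $i$ is tight by (6). By Lemma 4, for almost all $x$ the wide pieces contribute at least $-2^n\kappa\ge-\varepsilon$ to $M_x(\gamma)$.

Every other piece fixes at most $|I|+d\le2d$ coordinates, so its contribution is nonnegative by (D2). If $L$ covers $x$, then one of these pieces is marked. It has subcube $\rho$ and mass $4^{-n}\mathbb E\gamma$. Since $D(\rho)\ge1$, the lemma follows. ∎

## 6. Inclusion–exclusion and the proof of Theorem 5

A *chain* is a family of sets totally ordered by inclusion. Chains are needed only for real gates. For Boolean circuits, the chains in our application have at most two members, and the rounding step below can be omitted.

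**Lemma 7 (union lemma).** Let $\mathcal A,\mathcal B,\mathcal U$ be chains of subsets of $Y$. There are sets $Z\subseteq Y$ and $W\subseteq X$, each of measure at most $\Delta^{-2}$, with the following property.

Let $x\notin W$, and let $A\in\mathcal A$, $B\in\mathcal B$, $U\in\mathcal U$ satisfy $U\subseteq A\cup B$. If neither $A$ nor $B$ is an $x$-connector, then $U\setminus Z$ is not an $x$-connector.

*Proof.* *The separator.* For a type $L$, call $U\in\mathcal U$ *$L$-rich* if some $L$-flow $\gamma\le\mathbf 1_U$ has mass at least $\theta$. Otherwise call it *$L$-poor*.

If an $L$-rich member exists, fix such a flow $\gamma_L$ for the smallest one. If an $L$-poor member exists, let $Z_L$ be the set given by Lemma 3 for the largest one. If there is no $L$-poor member, put $Z_L=\emptyset$. Let $Z=\bigcup_LZ_L$. By (3), $\mu(Z)\le\Delta^2\theta=\Delta^{-2}$.

*Rounding.* For each integer $k\ge0$, keep the smallest member of $\mathcal A$ with measure in $[k\kappa,(k+1)\kappa)$, if there is one. This gives a family $\mathcal A'$ of at most $2\Delta^6$ sets. Every $A\in\mathcal A$ contains some $A'\in\mathcal A'$ with $\mu(A\setminus A')\le\kappa$. Define $\mathcal B'$ in the same way.

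*The exceptional set.* For all $A'\in\mathcal A'$, $B'\in\mathcal B'$ and all $L$ for which $\gamma_L$ exists, apply Lemma 5 to
$$\mathbf 1_{A'},\qquad\mathbf 1_{B'},\qquad\mathbf 1_{A'\cap B'},\qquad(\mathbf 1_{A'\cup B'}-\gamma_L)_+,$$
and apply Lemma 6 to $\gamma_L$. None of these functions depends on $x$. There are at most $5(2\Delta^6)^2\Delta^2\le\Delta^{15}$ applications. Let $W$ be the union of their exceptional sets. Then $\mu(W)\le\Delta^{-2}$.

*Inclusion–exclusion.* Let $x,A,B,U$ be as in the statement, with neither $A$ nor $B$ an $x$-connector. Suppose that $U\setminus Z$ supports a nonzero $L$-flow for a type $L$ covering $x$. By the choice of $Z_L$, the set $U$ is not $L$-poor. So $\gamma_L$ exists, and
$$\gamma_L\le\mathbf 1_U\le\mathbf 1_{A\cup B}.$$
Let $A'\subseteq A$ and $B'\subseteq B$ be the rounded sets. We have the identity
$$\gamma_L=\mathbf 1_{A'}+\mathbf 1_{B'}-\mathbf 1_{A'\cap B'}-(\mathbf 1_{A'\cup B'}-\gamma_L)_++(\gamma_L-\mathbf 1_{A'\cup B'})_+.$$
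Apply $M_x$. Each of the five signed terms contributes at most $\varepsilon$:

- For the first two, use Lemma 5(2), since $A'$ and $B'$ are not $x$-connectors.
- For the next two, use Lemma 5(1).
- The last is at most $1$ and is supported on $(A\setminus A')\cup(B\setminus B')$. By (1) and (2), it contributes at most $2^n\cdot2\kappa\le\varepsilon$.

Thus $M_x(\gamma_L)\le5\varepsilon$. On the other hand, Lemma 6 gives $M_x(\gamma_L)\ge4^{-n}\theta-\varepsilon$. Together these imply $\Delta\le6\cdot4^n$, contradicting (1). ∎

**Proof of Theorem 5.** Suppose the circuit has gates $g_1,\dots,g_s$, in topological order, with $s\le\Delta$. For each node $g$ and each $x\in X$, define
$$B_g(x)=\{y\in Y: g(v^y)<g(u^x)\}.$$
For fixed $g$, these sets form a chain as $x$ varies. If $g$ has predecessors $g'$ and $g''$, then monotonicity of the gate gives
$$B_g(x)\subseteq B_{g'}(x)\cup B_{g''}(x).\tag{9}$$
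If $g$ is a constant, then $B_g(x)$ is empty. If $g$ is the input $(c,a)$, then $B_g(x)$ is empty or equals $\{y:y[x]\text{ violates }c\}$. By Lemma 2, none of these sets is an $x$-connector.

We construct increasing sequences of sets $Z_k\subseteq Y$ and $W_k\subseteq X$, each of measure at most $k\Delta^{-2}$, with the following invariant:

> If $x\notin W_k$ and $g$ is an input, a constant or one of $g_1,\dots,g_k$, then $B_g(x)\setminus Z_k$ is not an $x$-connector.

Start with $Z_0=W_0=\emptyset$. If $g_k$ has predecessors $g',g''$, apply Lemma 7 to the chains
$$\{B_{g'}(x)\setminus Z_{k-1}\}_{x\in X},\qquad\{B_{g''}(x)\setminus Z_{k-1}\}_{x\in X},\qquad\{B_{g_k}(x)\setminus Z_{k-1}\}_{x\in X}.$$
Put $Z_k=Z_{k-1}\cup Z$ and $W_k=W_{k-1}\cup W$. The invariant holds for $g_k$ by (9) and Lemma 7. It persists for earlier nodes because subsets of non-connectors are non-connectors.

At the output node, $B_g(x)=Y$ for every $x$. So $Y\setminus Z_s$ is not an $x$-connector for any $x\notin W_s$. Since $\mu(W_s)+\Delta^{-17}<1$, Lemma 5(2) gives an $x$ with $M_x(\mathbf 1_{Y\setminus Z_s})\le\varepsilon$. But (1) and (2) give
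$$M_x(\mathbf 1_{Y\setminus Z_s})\ge1-2^n\mu(Z_s)\ge1-2^n/\Delta>\varepsilon.$$
This is a contradiction. ∎

## 7. Applications

### 7.1 The constraint system

For every sufficiently large even $m$, there is an explicit cubic graph $G$ on $m$ vertices with second eigenvalue at most $2.9$ [Alo21]. Let $\partial R$ be the set of edges leaving a vertex set $R$. The standard spectral bound gives
$$|\partial R|\ge|R|/20\qquad\text{whenever }|R|\le m/2.\tag{10}$$
Number the edges $1,\dots,n$, where $n=3m/2$. Let $I_c$ be the set of three edges at vertex $c$. Fix bits $\tau_c$ with odd sum. The *Tseitin system* $\Phi$ has one constraint for each vertex:
$$\sum_{i\in I_c}z_i=\tau_c\pmod2.$$
It is unsatisfiable, because the constraints sum to $0=1$.

The next lemma is the standard construction of [Gri01, Sch08]. We include the proof to verify (D2).

**Lemma 8.** The system $\Phi$ has a pseudo-density of degree $2d$, where $d=\lfloor m/160\rfloor$.

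*Proof.* For a vertex set $R$, put
$$\chi_R(z)=(-1)^{\sum_{c\in R}\tau_c+\sum_{i\in\partial R}z_i}.$$
Then $\chi_R\chi_{R'}=\chi_{R\triangle R'}$. Let $D$ be the sum of $\chi_R$ over all $R$ with $|R|\le m/2$ and $|\partial R|\le2d$. Clearly $|D|\le2^m\le2^n$.

Let $|\rho|\le2d$. Let $\mathcal G_\rho$ consist of the sets $R$ with $|R|\le m/2$ such that $\rho$ fixes every edge of $\partial R$. For $R\in\mathcal G_\rho$, the function $\chi_R$ is constant on $\rho$. All other terms of $D$ average to zero on $\rho$. Hence
$$D(\rho)=\sum_{R\in\mathcal G_\rho}\chi_R(\rho).$$
By (10), every member of $\mathcal G_\rho$ has size at most $40d\le m/4$. So $\mathcal G_\rho$ is a group under symmetric difference, and $R\mapsto\chi_R(\rho)$ is a character of it. The sum is therefore $0$ or $|\mathcal G_\rho|$, which proves (D2).

If $\rho$ fixes nothing, then $\mathcal G_\rho=\{\emptyset\}$, which completes (D1). If $c$ is violated throughout $\rho$, then $\rho$ fixes all of $I_c$. So $\{c\}\in\mathcal G_\rho$ and $\chi_{\{c\}}(\rho)=-1$. The character is then nontrivial, which proves (D3). ∎

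For large $m$ we have $d\ge n/300=m/200$. Let $q_0$ be the constant of Theorem 5 for $\delta=1/300$. For all large even $m$ and all $q\ge q_0$, a monotone real circuit that accepts all $u^x$ and rejects all $v^y$ has size greater than
$$\Delta\ge q^{m/6000}.\tag{11}$$
The number of inputs is $mq^3$.

### 7.2 Proof of Theorem 1

Take $q=q_0$. Introduce unknowns $\xi_{i,j}$ over $\mathbb F_2$, for $i\in[n]$ and $j\in[q]$. Associate with input $(c,a)$ the equation
$$\sum_{i\in I_c}\xi_{i,a_i}=\tau_c.\tag{12}$$
Let $f(u)=1$ if and only if the equations with $u_{c,a}=1$ have no common solution.

This function is monotone. It lies in $\mathsf{NC}^2$, because matrix rank over $\mathbb F_2$ does [Mul87]. It equals $1$ exactly when the selected equations span the equation $0=1$. This is a monotone span program with one vector per input.

The equations selected by $u^x$ form a copy of $\Phi$, so $f(u^x)=1$. The equations selected by $v^y$ are satisfied by $\xi=y$, so $f(v^y)=0$. Given a large $N$, take the largest even $m$ with $mq_0^3\le N$ and add dummy inputs. Then (11) gives the bound $2^{\Omega(N)}$. ∎

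### 7.3 Proof of Theorem 2

First let $k$ exceed a sufficiently large constant $k_0$. Let $m$ be the largest even integer at most $k/q_0^3$, and put
$$q=\big\lfloor((V-k)/m)^{1/3}\big\rfloor.$$
Since $V-k\ge V/2\ge k$, we have $q\ge q_0$ and $q^3\ge(V-k)/(8m)\ge V/k$.

Fix a tournament on the $m$ constraints in which every out-degree is positive. Given an input $u$, form an $m$-partite graph on the pairs $(c,a)$. For each arc $c\to c'$, join $(c,a)$ to $(c',a')$ if $u_{c,a}=1$ and $a,a'$ agree on $I_c\cap I_{c'}$. Each edge indicator is an input variable or a constant.

This graph has an $m$-clique exactly when some $x\in X$ satisfies $u_{c,\,x|_{I_c}}=1$ for all $c$. That holds for every positive test input. It fails for $v^y$, since otherwise $y[x]$ would satisfy $\Phi$.

Add $k-m$ vertices adjacent to each other and to all previous vertices. There are now $mq^3+k-m\le V$ vertices, and we pad to $V$ with isolated vertices. A circuit for $k$-clique then separates the test inputs with no extra gates. By (11), its size is at least
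$$q^{m/6000}\ge(V/k)^{m/18000}\ge\binom Vk^{\Omega(1)}.$$
The last step uses $m=\Omega(k)$ and $\binom Vk\le(eV/k)^k\le(V/k)^{3k}$.

For $2\le k\le k_0$, the function depends on all its inputs. So it needs at least $\binom V2-1\ge V\ge\binom Vk^{1/k_0}$ gates. ∎

### 7.4 Proof of Theorem 3

We use Pudlák's interpolation theorem [Pud97]. Let $A(p,u)\wedge B(\xi,u)$ be an unsatisfiable CNF on disjoint sets of variables $p,\xi,u$, where $u$ occurs only positively in $A$. A cutting planes refutation yields a monotone real circuit that outputs $1$ whenever $A(\cdot,u)$ is satisfiable, and $0$ whenever $B(\cdot,u)$ is satisfiable. Its size is polynomial in the number of lines and variables.

Take $q=q_0$. Let $A$ consist of the clauses
$$\bigvee_{j\in[q]}p_{i,j}\quad\text{for all }i,\qquad\quad u_{c,a}\vee\bigvee_{i\in I_c}\neg p_{i,a_i}\quad\text{for all }(c,a).$$
For each $(c,a)$, let $B$ contain the four clauses stating that $u_{c,a}$ implies equation (12).

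The conjunction is unsatisfiable: choosing one true $p_{i,x_i}$ for each $i$ would force $\xi[x]$ to satisfy $\Phi$. Moreover, $A(\cdot,u^x)$ and $B(\cdot,v^y)$ are satisfiable for all $x$ and $y$.

Split long clauses into clauses of width three, using fresh variables for each clause. This preserves all the stated properties. The resulting formula has $O(m)$ variables and clauses. By interpolation and (11), every refutation has $2^{\Omega(m)}$ lines. ∎

### 7.5 Proof of Theorem 4

Take $q=q_0$. Following [GJW18], let $H$ be the graph on the pairs $(c,a)$ in which two pairs are adjacent if they assign different values to a common coordinate. It has $mq_0^3$ vertices and maximum degree at most $4q_0^3$.

A stable set of $H$ has at most $m$ vertices. The stable sets of size $m$ are exactly those with indicator vectors $u^x$. Let $\operatorname{viol}(z)\ge1$ be the number of constraints violated by $z$. Since
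$$\langle v^y,u^x\rangle=m-\operatorname{viol}(y[x]),$$
the inequality $\langle v^y,u\rangle\le m-1$ is valid for the stable set polytope. Its slack at $u^x$ is $\operatorname{viol}(y[x])-1$.

By Yannakakis's theorem [Yan91] (see [GJW18, Section 1.3]), an extension with $r-1$ facets gives a nonnegative factorization
$$\operatorname{viol}(y[x])-1=\sum_{k=1}^r\alpha_k(x)\beta_k(y).$$
Discard zero terms and rescale so that $\max\beta_k=1$. Then $\alpha_k(x)\le m$.

The assignments violating a given constraint form a disjoint union of four subcubes, each fixing three coordinates. By (D1) and (D3), applying $M_x$ to the left side gives $-1$.

If $r<\Delta^{17}$, then some $x$ satisfies Lemma 5(1) for every $\beta_k$. For this $x$ we get $-1\ge-rm\varepsilon$. Hence
$$r\ge\min\{\Delta^{17},\Delta^5/m\}=2^{\Omega(m)}.$$
Adding isolated vertices gives every large $N$. ∎

The stable set polytope of $H$ is a projection of a face of its Boolean quadric polytope. The latter is affinely isomorphic to the multi-separator polytope of $H$ whose interactions are the edges [ADINZ26, Section 5.1]. So these two polytopes also have extension complexity exponential in their dimension.

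### 7.6 Scope

The constants in our exponents are very small, and we have not optimized them. Theorem 5 requires a pseudo-density of linear degree that satisfies (D2). It does not give constant-size lifting from resolution width for arbitrary formulas.
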